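\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\Forb}{\mathsf{Forb}}
\newcommand{\len}{\ell}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Randomly removing arbitrary minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Sidiropoulos (2010) proved that graphs of genus $g$ embed into distributions over planar graphs with distortion $O(\log g)$. We show that this is one case of a theorem about all minors. For every $2$-connected graph $H$ on $h$ vertices, a graph with no $k$ disjoint $H$-minors embeds into a distribution over $H$-minor-free graphs with distortion $O(\log(kh))$. The dependence on $k$ is optimal for every $H$. Thus a metric form of the Erd\H{o}s--P\'osa property holds even for non-planar $H$, where the property itself fails.

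Unboundedly many copies of $H$ can also be removed, provided they are nested to bounded depth. In particular, if every block of a graph $X$ has at most $t \geq 3$ vertices, then $X$-minor-free graphs embed into $K_t$-minor-free graphs with distortion nearly linear in the size of $X$. Among the families whose excluded minors have $3$-connected blocks, we determine exactly which ones can be randomly planarized with constant distortion; all the others require $\Theta(\log n)$. Our results are obtained by cutting the graph, around each vertex, at the scale at which the minor first appears.
\end{abstract}

\section{Introduction}

Many problems about distances become easier when the underlying graph is a tree, is planar, or excludes some other small minor. A standard way to exploit this is to replace the input by a random graph from a simpler family, so that no distance shrinks and every distance grows by a factor of at most $D$ in expectation (see Section~\ref{sec:prelims}). Improving on Bartal \cite{Bar96}, Fakcharoenphol, Rao, and Talwar \cite{FRT04} showed that every $n$-vertex graph can be replaced by a random tree with $D=O(\log n)$. One would like to know which topological features of a graph can be removed at a price that does not depend on $n$.

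The best understood feature is a handle. Indyk and Sidiropoulos \cite{IS07} embedded graphs of genus $g$ into random planar graphs with distortion $2^{O(g)}$. Borradaile, Lee, and Sidiropoulos \cite{BLS10} reduced this to $O(g^2)$ and proved a lower bound of $\Omega(\log g)$. Sidiropoulos \cite{Sid10} matched the lower bound, and Makarychev and Sidiropoulos \cite{MS12} did so by an algorithm that is not given a drawing. These proofs find a system of paths whose removal simplifies the surface, and then cut along it at random.

Other features have been treated by separate arguments. Apex vertices can be removed by the Peeling Lemma of Lee and Sidiropoulos \cite{LS09}. Graphs of bounded pathwidth \cite{LS13} and of bounded outerplanarity \cite{CGNRS06,CCELV26} embed into random trees. In the other direction, Chakrabarti, Jaffe, Lee, and Vincent \cite{CJLV08} showed that a family closed under gluing along edges admits no simplification at all with distortion $o(\log n)$. We know of no general principle that covers the ground between these results.

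In the present paper we show that any minor can be removed unless it recurs at unboundedly many levels. First, let $H$ be a $2$-connected graph on $h$ vertices. We prove that {\em every graph with no $k$ disjoint $H$-minors embeds into random $H$-minor-free graphs with distortion $O(\log(kh))$} (Theorem~\ref{thm:packing}). If $H$ is planar, then a bounded set of vertices meets all the $H$-minors \cite{RS86}, and bounded distortion follows by peeling that set. For every non-planar $H$ such a set can fail to exist \cite{RS86}, and we are not aware of any earlier bound for general $H$. The theorem allows several minors to be removed together, and the $O(\log g)$ bound for genus becomes a special case whose proof uses no cut graph.

Second, we allow any number of disjoint copies of $H$. An {\em $H$-tower} is obtained from $H$ by repeatedly replacing every vertex with a copy of $H$. We prove that {\em a $K_r$-minor-free graph containing no $H$-tower of height $d$ as a minor embeds into random $H$-minor-free graphs with distortion $O(d\log^3 r)$} (Theorem~\ref{thm:tower}). It follows that every proper minor-closed family embeds, with constant distortion, into the graphs whose blocks recur in the family to every height. For bounded genus these are the planar graphs, and for bounded pathwidth they are the forests.

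\medskip
\noindent {\bf Cutting at the scale of the obstacles.} An arbitrary minor gives us no surface to cut and no small set to delete. We look instead at the least radius $\rho(x)$ for which the ball around $x$ contains a copy of $H$. This function is $1$-Lipschitz, so the graph can be randomly cut into pieces whose size near $x$ is a small multiple of $\rho(x)$ (Section~\ref{sec:partition}). No piece contains $H$, and each edge pays for only one scale. The pieces must then be put back together. Every vertex $x$ lies within $4\rho(x)$ of a set $Z$ of vertices that are centers of disjoint balls, each containing $H$. If $H$ has few disjoint copies, then $Z$ is small, and we hang the pieces from a random tree on $Z$ (Section~\ref{sec:few}). In general, we hang them from a random minor on $Z$ in which every branch set contains one of these balls. If that minor contains $H$, then we have found a taller tower (Sections~\ref{sec:rich} and~\ref{sec:apply}).

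Partitions at a varying scale are used in this way by Lee and Naor \cite{LN05} and in the Peeling Lemma, where the scale is the distance to a given set. The random tree is that of \cite{CKR05,FRT04}, and the random minor comes from Englert et al.\ \cite{EGK14}. Induction on minors whose branch sets contain prescribed subgraphs is a technique from structural graph theory \cite{DHH24,HLMR25}. What is new here is the choice of the scale $\rho$, which lets these tools act on an arbitrary minor.

\medskip

In Section~\ref{sec:lower} we show that the dependence on $k$ and on $d$ is optimal, and we obtain a dichotomy. Suppose that every block of every excluded minor of a family is $3$-connected or has at most three vertices. Then the family can be randomly planarized with constant distortion if and only if one of its excluded minors has all its blocks contained in $K_5$ as minors, and one has all its blocks contained in $K_{3,3}$ as minors. Otherwise the distortion is $\Theta(\log n)$. We do not classify all minor-closed families, and we show that a new obstruction appears beyond this range: excluding $K_5$ and a subdivision of $K_{3,3}$ does not suffice for planarization.

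\subsection{Preliminaries}
\label{sec:prelims}

All graphs are finite. A {\em metric graph} is a connected graph $G=(V,E)$ with non-negative edge lengths $\len$, and $d_G$ is its shortest-path distance. The graphs that we embed have positive lengths. We write $B(x,t)=\{y \in V: d_G(x,y)\leq t\}$. The induced subgraph $G[B(x,t)]$ contains a shortest path from $x$ to each of its vertices, and in particular it is connected.

\paragraph{Minors and blocks}
A {\em model} of $H$ in $G$ assigns disjoint connected {\em branch sets} to the vertices of $H$, so that adjacent vertices receive sets joined by an edge. If a model exists, then $H$ is a {\em minor} of $G$. When $G$ is connected, the branch sets of any model can be enlarged to cover $V(G)$. We write $\Forb(\mathcal X)$ for the family of graphs with no minor in $\mathcal X$. A minor-closed family is {\em proper} if it omits some graph.

A {\em block} is a maximal connected subgraph with no cut vertex of its own. A $2$-connected minor of a graph is a minor of one of its blocks. A proper minor-closed family is {\em addable} if its excluded minors are $2$-connected. Such a family contains every graph whose blocks are single edges or members of the family. Examples are the planar graphs and $\Forb(H)$ for $2$-connected $H$.

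\paragraph{Metric embeddings}
A {\em stochastic $D$-embedding} of $G$ into a family $\mathcal G$ consists of a random metric graph $\Gamma\in\mathcal G$ and a random map $F:V(G)\to V(\Gamma)$ such that, for all $x,y \in V(G)$,
\[
d_\Gamma(F(x),F(y))\geq d_G(x,y) \quad\text{always},
\qquad
\E\, d_\Gamma(F(x),F(y))\leq D\, d_G(x,y).
\]
We call $D$ the {\em distortion}. For the second condition it suffices to bound the expectation by $D\,\len(xy)$ for every edge $xy$. We write $\mathcal F\rightsquigarrow\mathcal G$ if one value of $D$ works for all metric graphs in $\mathcal F$.

A {\em host} for $G$ is a metric graph $\Gamma$ with maps $F:V(G)\to V(\Gamma)$ and $\pi:V(\Gamma)\to V(G)$ such that $\pi\circ F$ is the identity and every edge $ab$ of $\Gamma$ has length at least $d_G(\pi(a),\pi(b))$. For a host, the first condition above holds by the triangle inequality.

\section{Random removal of minors}

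We first remove an arbitrary collection of connected subgraphs, and then specialize to the subgraphs containing a given minor.

\subsection{The partition lemma}
\label{sec:partition}

For a partition $P$, we write $P(x)$ for the part containing $x$.

\begin{definition}[Decomposable graph]
Let $\beta\geq 2$. A metric graph $G$ is {\em $\beta$-decomposable} if for every $\Delta>0$ there is a random partition $P$ of $V(G)$, with all parts of $d_G$-diameter at most $\Delta$, such that $\Pr[P(x)\neq P(y)]\leq\beta\, d_G(x,y)/\Delta$ for all $x,y$.
\end{definition}

Klein, Plotkin, and Rao \cite{KPR93} showed that excluding a minor bounds $\beta$. The optimal bound follows from the padded decompositions of Conroy and Filtser.

\begin{theorem}[\cite{CF25}]
\label{thm:cf}
For $r \geq 3$, every $K_r$-minor-free metric graph is $O(\log r)$-decomposable.
\end{theorem}

\begin{definition}[Obstacles]
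Fix a non-empty collection of connected subgraphs of $G$, each with at least two vertices, and call them {\em obstacles}. A subgraph of $G$ is {\em clear} if it contains no obstacle. For $x\in V$, let
\[
\rho(x)=\min\{t\geq 0: G[B(x,t)]\text{ is not clear}\}.
\]
\end{definition}

Observe that $\rho(x)>0$. Since $B(x,t)\subseteq B(y,t+d_G(x,y))$, we also have
\begin{equation}\label{eq:lip}
|\rho(x)-\rho(y)|\leq d_G(x,y).
\end{equation}

\begin{lemma}\label{lem:net}
There are a set $Z\subseteq V$ and a map $z:V\to Z$ such that $d_G(x,z(x))\leq 4\rho(x)$ for all $x \in V$, and
\begin{equation}\label{eq:sep}
d_G(y,y')>4\max\{\rho(y),\rho(y')\}\qquad\text{for all distinct } y,y'\in Z.
\end{equation}
In particular, the balls $B(y,\rho(y))$ with $y\in Z$ are disjoint, and each contains an obstacle.
\end{lemma}

\begin{proof}
Scan the vertices in non-decreasing order of $\rho$. If some vertex already in $Z$ is within distance $4\rho(x)$ of the current vertex $x$, let $z(x)$ be such a vertex. Otherwise add $x$ to $Z$ and put $z(x)=x$. The later of two vertices of $Z$ has the larger value of $\rho$, which gives \eqref{eq:sep}.
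\end{proof}

\begin{lemma}[Partition Lemma]\label{lem:partition}
If $G$ is $\beta$-decomposable, then there is a random partition $P$ of $V$, with an integer $i_C$ and a vertex $c_C\in C$ for each part $C$, such that the following hold.
\begin{enumerate}
\item[(i)] For every $x\in C$, we have $\rho(x)/2<2^{i_C}<2\rho(x)$.
\item[(ii)] The graph $G_C=G[B(c_C,2^{i_C-3})]$ is clear and contains every vertex of $C$.
\item[(iii)] For all $u,v\in V$, we have $(\rho(u)+\rho(v))\Pr[P(u)\neq P(v)]\leq 36\beta\, d_G(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\theta\in[0,1)$ uniformly, and put $i(x)=\lfloor\log_2\rho(x)+\theta\rfloor$. Then $\rho(x)/2<2^{i(x)}<2\rho(x)$. Independently of $\theta$, sample for each integer $i$ a partition $P_i$ witnessing decomposability with $\Delta=2^{i-3}$. Two vertices $x,y$ lie in the same part of $P$ if $i(x)=i(y)$ and $P_{i(x)}(x)=P_{i(x)}(y)$. Let $i_C$ be the common value of $i$ on the part $C$, and let $c_C$ be any vertex of $C$. This gives (i). The part $C$ has diameter at most $2^{i_C-3}<\rho(c_C)$, which gives (ii).

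Write $\delta=d_G(u,v)$ and $\mu=\min\{\rho(u),\rho(v)\}$. By \eqref{eq:lip},
\[
\Pr[i(u)\neq i(v)]\leq|\log_2\rho(u)-\log_2\rho(v)|\leq\frac{3\delta}{2\mu}.
\]
For any value of $\theta$ with $i(u)=i(v)=i$, the partition $P_i$ separates $u$ from $v$ with probability at most $\beta\delta/2^{i-3}\leq 16\beta\delta/\mu$. Finally, $\rho(u)+\rho(v)\leq 2\mu+\delta$. Hence the left side of (iii) is at most $(3+32\beta)\delta+\delta\leq 36\beta\delta$.
\end{proof}

As an illustration, take a large planar grid with one tiny handle, and let the obstacles be the connected non-planar subgraphs. Near the handle, $\rho$ is about the size of the handle, and the partition breaks it apart. Farther away, $\rho$ is about the distance to the handle, and the parts grow accordingly. By (iii), we can afford a detour of length $O(\rho(u)+\rho(v))$ for every edge $uv$ that is cut. In this example it suffices to join every part to one vertex of the handle.

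\subsection{Removing few obstacles}
\label{sec:few}

When there are several obstacles, we join the parts by a random tree. We sample it so that its cost is added to the cost of the partition, rather than multiplied by it.

\begin{theorem}\label{thm:few}
Let $G$ be a $\beta$-decomposable metric graph in which at most $k$ obstacles are pairwise vertex-disjoint. Then $G$ admits a stochastic $O(\beta+\log k)$-embedding into graphs obtained from a tree by attaching copies of connected clear subgraphs of $G$, each by a single edge.
\end{theorem}

\begin{proof}
Let $Z$ be given by Lemma~\ref{lem:net}, so that $|Z|\leq k$. Sample $P$ from the Partition Lemma. Independently, choose a uniformly random ordering of $Z$ and a uniformly random $\alpha\in[1,2]$.

For $x\in C\in P$, put $j(x)=i_C+3$. Then $d_G(x,Z)\leq 4\rho(x)<2^{j(x)}$. For every integer $j\geq j(x)$ we can therefore define
\[
\lambda_j(x)=\text{the first } y\in Z\text{ in the ordering with } d_G(x,y)\leq\alpha 2^j.
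\]
Fix $J\geq\max_x j(x)$ with $2^J$ at least the diameter of $G$. The map $\lambda_J$ is constant.

Let $T$ be the tree whose nodes of level $j$ are the sequences $(\lambda_J(x),\lambda_{J-1}(x),\ldots,\lambda_j(x))$ with $j(x)\leq j\leq J$. The parent of a node of level $j<J$ is obtained by dropping its last entry, and the edge between them has length $2^{j+3}$. Let $\pi$ send each node to its last entry. Let $a(x)$ be the node of level $j(x)$ defined by $x$.

For each pair $(C,a)$ of the form $(P(x),a(x))$, take a new copy of $G_C$. Join its copy of $c_C$ to $a$ by an edge of length $2^{j(x)+2}$, and let $\pi$ send each copied vertex to its original. Call the resulting graph $\Gamma$, and let $F(x)$ be the copy of $x$ in the graph attached for $(P(x),a(x))$. This is a host, because
\[
d_G(\lambda_j(x),\lambda_{j+1}(x))\leq 6\cdot 2^j
\qquad\text{and}\qquad
d_G(c_{P(x)},\lambda_{j(x)}(x))\leq 2^{j(x)-6}+2^{j(x)+1}.
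\]
The distance from $F(x)$ to $a(x)$ is at most $2^{j(x)+3}$. Summing the lengths of the tree edges, the distance from $F(x)$ to the ancestor of $a(x)$ at any level $m\geq j(x)$ is at most $2^{m+3}$.

Fix an edge $uv$, and put $m=\max\{j(u),j(v)\}$. Let $\mathcal E_j$ be the event that $j\geq m$ and $\lambda_j(u)\neq\lambda_j(v)$. There are three cases.
\begin{itemize}
\item Some $\mathcal E_j$ occurs. For the largest such $j$, the nodes $a(u)$ and $a(v)$ have a common ancestor at level $j+1$. Thus $d_\Gamma(F(u),F(v))\leq 2^{j+5}$.
\item No $\mathcal E_j$ occurs, and $P(u)\neq P(v)$. There is a common ancestor at level $m$. Thus $d_\Gamma(F(u),F(v))\leq 2^{m+4}\leq 256(\rho(u)+\rho(v))$.
\item No $\mathcal E_j$ occurs, and $P(u)=P(v)$. Then $a(u)=a(v)$, so $F(u)$ and $F(v)$ lie in the same copy of an induced subgraph. Thus $d_\Gamma(F(u),F(v))\leq\len(uv)$.
\end{itemize}
By part (iii) of the Partition Lemma,
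\begin{equation}\label{eq:three}
\E\, d_\Gamma(F(u),F(v))\leq (1+256\cdot 36\beta)\,\len(uv)+32\sum_j 2^j\Pr[\mathcal E_j].
\end{equation}

It remains to bound the last sum, which we do as in \cite{CKR05,FRT04}. For $y\in Z$, let $p_y\leq q_y$ be the two distances $d_G(y,u)$ and $d_G(y,v)$. List $Z$ as $y_1,y_2,\ldots$ in non-decreasing order of $p_y$. Suppose that $\mathcal E_j$ occurs, and let $y_s$ be whichever of $\lambda_j(u)$ and $\lambda_j(v)$ comes first in the random ordering. Then $p_{y_s}\leq\alpha 2^j<q_{y_s}$, and $y_s$ precedes all of $y_1,\ldots,y_{s-1}$ in the random ordering. For fixed $s$, the second event has probability $1/s$ and is independent of $\alpha$. Since $\alpha 2^j$ is uniform in $[2^j,2^{j+1}]$,
\[
\sum_j 2^j\Pr[\mathcal E_j]
\leq\sum_{s=1}^{|Z|}\frac1s\sum_j\Bigl|[p_{y_s},q_{y_s})\cap[2^j,2^{j+1}]\Bigr|
\leq\sum_{s=1}^{|Z|}\frac{q_{y_s}-p_{y_s}}{s}
\leq(1+\ln k)\,\len(uv).
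\]
Together with \eqref{eq:three}, this proves the theorem.
\end{proof}

\begin{theorem}\label{thm:packing}
Let $\mathcal G$ be an addable family with $K_h\notin\mathcal G$, and let $k\geq 1$. If a metric graph $G$ has at most $k$ pairwise vertex-disjoint subgraphs outside $\mathcal G$, then $G$ admits a stochastic $O(\log(kh))$-embedding into $\mathcal G$. The implied constant is absolute.
\end{theorem}

\begin{proof}
We may assume that $G\notin\mathcal G$. Let the obstacles be the connected subgraphs of $G$ outside $\mathcal G$. A model of $K_{(k+1)h}$ would contain $k+1$ disjoint models of $K_h$, so $G$ has no $K_{(k+1)h}$ minor. By Theorem~\ref{thm:cf}, it is $O(\log(kh))$-decomposable. Now apply Theorem~\ref{thm:few}. Every block of the resulting graph is a single edge or a member of $\mathcal G$, so that graph belongs to $\mathcal G$.
\end{proof}

Taking $\mathcal G=\Forb(H)$ gives the statement in the introduction. Taking $\mathcal G$ to be the planar graphs gives distortion $O(\log k)$ for all graphs with at most $k\geq 2$ disjoint non-planar subgraphs. Since planar metrics embed into $L_1$ with constant distortion \cite{OAI26}, these graphs embed into $L_1$ with distortion $O(\log k)$.

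Euler genus is additive over components \cite{MT01}. Hence, if deleting $a$ vertices leaves a graph of orientable or non-orientable genus $g$, we may take $k=a+2g$. The case $a=0$ is the theorem of \cite{Sid10}. Note also that the construction consults $\mathcal G$ only to compute $\rho$, which takes at most $|V|^2$ membership tests.

\subsection{Rich minors and towers}
\label{sec:rich}

When $Z$ is large, we cannot afford a tree on $Z$. We use a minor of $G$ instead.

\begin{theorem}[Connected $0$-extension, \cite{EGK14}]\label{thm:egk}
Let $G$ be a metric graph that is $\beta$-decomposable under every choice of edge lengths, and let $Z\subseteq V$ be non-empty. There is a random partition of $V$ into connected sets $V_y\ni y$, one for each $y\in Z$, with the following property. Let $M$ be the graph on $Z$ that has an edge $yy'$ of length $d_G(y,y')$ whenever an edge of $G$ joins $V_y$ to $V_{y'}$. Then $\E\, d_M(y,y')\leq O(\beta\log\beta)\, d_G(y,y')$ for all $y,y'\in Z$.
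\end{theorem}

Following \cite{DHH24,HLMR25}, we call a model {\em rich} if each of its branch sets contains an obstacle.

\begin{lemma}\label{lem:rich}
Let $G$ be $K_r$-minor-free, and let $Z$ be given by Lemma~\ref{lem:net}. There is a random metric graph $M$ on $Z$ that always has a rich model in $G$, in which every edge $yy'$ has length at least $d_G(y,y')$, and such that
\[
\E\, d_M(y,y')\leq S\, d_G(y,y')\qquad\text{for all } y,y'\in Z,
\]
where $S=O(\log^2 r)$ depends only on $r$.
\end{lemma}

\begin{proof}
Form $G'$ by contracting each ball $B_y=B(y,\rho(y))$, for $y\in Z$, to its center $y$. Increase the length of each surviving edge by $\rho(y)$ for each ball $B_y$ that contains one of its ends. Every edge of $G'$ is then at least as long as the $d_G$-distance between its ends, so $d_{G'}\geq d_G$ on $Z$.

We claim that $d_{G'}\leq 2d_G$ on $Z$. Take a shortest path in $G$ between two vertices of $Z$, and split it at every vertex that lies in one of the balls. Discard the subpaths that begin and end in the same ball. The others form a walk in $G'$ with the same ends. By \eqref{eq:sep}, a subpath between distinct balls $B_y$ and $B_{y'}$ has length at least
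\[
d_G(y,y')-\rho(y)-\rho(y')>\rho(y)+\rho(y').
\]
Its length in $G'$ is therefore at most twice its length in $G$, which proves the claim.

The graph $G'$ is $K_r$-minor-free. Apply Theorems~\ref{thm:cf} and~\ref{thm:egk} to $G'$ and $Z$ to obtain $M$. After the contractions are undone, the branch set of $y$ contains $B_y$, and hence contains an obstacle.
\end{proof}

\begin{definition}[Tower]
Let $H$ be $2$-connected. An {\em $H$-tower of height $0$} is a single vertex. An {\em $H$-tower of height $d+1$} consists of disjoint $H$-towers $T_y$ of height $d$, one for each $y\in V(H)$, together with one edge between $T_y$ and $T_{y'}$ for each edge $yy'$ of $H$. The ends of this edge within $T_y$ and $T_{y'}$ are arbitrary. We say that $H$ {\em recurs} in a minor-closed family if the family contains an $H$-tower of every height.
\end{definition}

Towers are connected, and the only tower of height $1$ is $H$.

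\begin{lemma}\label{lem:grow}
Suppose that $G$ has a model of $H$ in which each branch set induces a graph with an $H$-tower of height $d$ as a minor. Then $G$ has an $H$-tower of height $d+1$ as a minor.
\end{lemma}

\begin{proof}
Inside each branch set, enlarge the model of the tower until it covers that branch set. Contract the branch sets of these smaller models. For each edge of $H$, an edge of $G$ still joins the two corresponding towers.
\end{proof}

The next lemma shows that tall towers contain all graphs with suitable blocks.

\begin{lemma}\label{lem:blocks}
Let $H$ be $2$-connected and vertex-transitive, and let $X$ be a graph whose blocks are all minors of $H$. Then $X$ is a minor of every $H$-tower of height $2|V(X)|$.
\end{lemma}

\begin{proof}
By adding edges between components, we may assume that $X$ is connected. Let $b<|V(X)|$ be the number of its blocks that contain an edge. We prove the following by induction on $b$: if $T$ is a tower of height at least $2b$, and $x\in V(X)$ and $w\in V(T)$ are arbitrary, then $T$ has a model of $X$ in which the branch set of $x$ contains $w$. This is trivial for $b=0$.

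Let $b\geq 1$. Let $T_y$, for $y\in V(H)$, be the towers that make up $T$, and suppose that $w\in T_{y_0}$. Put $R_{y_0}=T_{y_0}$. For $y\neq y_0$, at most $|V(H)|-1$ edges leave $T_y$. Thus one of the $|V(H)|$ towers that make up $T_y$ meets none of these edges. Call it $T'_y$, and put $R_y=T_y-T'_y$. Since $H$ is $2$-connected, $R_y$ is connected and has a neighbor $w_y \in T'_y$. The sets $V(R_y)$ form a model of $H$, and each $T'_y$ has height at least $2b-2$.

Suppose first that $x$ lies in more than one block. Write $X=X_1\cup X_2$, where $X_1$ and $X_2$ are connected, share only $x$, and have fewer blocks than $X$. Choose distinct $y_1,y_2\neq y_0$. By induction, $T'_{y_i}$ has a model of $X_i$ in which the branch set of $x$ contains $w_{y_i}$. Merging these two branch sets with all the sets $R_y$ gives the required model.

Suppose now that $x$ lies in a single block $Y$. By vertex-transitivity, $H$ has a model of $Y$ in which the branch set of $x$ contains $y_0$. Replacing each $y$ by $R_y$ gives a model of $Y$ in $T$ in which the branch set of $x$ contains $w$. For each $x'\in V(Y)\setminus\{x\}$, let $X'$ be the component of $X-E(Y)$ that contains $x'$, and choose a vertex $y$ of $H$ in the branch set of $x'$. By induction, $T'_y$ has a model of $X'$ in which the branch set of $x'$ contains $w_y$. Merge the two branch sets of $x'$. Doing this for every $x'$ gives the required model of $X$.
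\end{proof}

\subsection{Applying the Partition Lemma recursively}
\label{sec:apply}

We now remove towers one level at a time. To keep the losses at different levels from multiplying, we also control the expected radius of the host.

\begin{theorem}\label{thm:tower}
Let $H$ be $2$-connected, and let $r \geq 3$ and $d\geq 1$. Let $G$ be a $K_r$-minor-free metric graph with no $H$-tower of height $d$ as a minor. Then $G$ admits a stochastic $O(d\log^3 r)$-embedding into graphs in which every $2$-connected block is an $H$-minor-free minor of $G$. In particular, these graphs are $H$-minor-free.
\end{theorem}

\begin{proof}
Let $\beta=O(\log r)$ be given by Theorem~\ref{thm:cf}, and let $S\geq 1$ be given by Lemma~\ref{lem:rich}. Fix $o\in V$, and put $R=\max_x d_G(o,x)$. By induction on $d$, we construct a random host $\Gamma$ with the required blocks, and a vertex $o^*$ of $\Gamma$ with $\pi(o^*)=o$, such that
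\begin{align}
\E\, d_\Gamma(o^*,F(x))&\leq 12SR &&\text{for all } x\in V,\label{eq:radius}\\
\E\, d_\Gamma(F(u),F(v))&\leq A_d\,\len(uv) &&\text{for all } uv\in E,\label{eq:stretch}
\end{align}
where $A_d=1+505(d-1)\beta S$. For $d=1$, take $\Gamma=G$ and $o^*=o$.

Let $d\geq 2$, and let the obstacles be the connected subgraphs of $G$ that have an $H$-tower of height $d-1$ as a minor. If there are none, we are done by induction. Otherwise $\rho(x)\leq 2R$ for all $x$. Let $Z$ and $z$ be given by Lemma~\ref{lem:net}. Independently sample $M$ from Lemma~\ref{lem:rich} and $P$ from the Partition Lemma.

The graph $M$ is $H$-minor-free. Indeed, a model of $H$ in $M$ would give a rich model of $H$ in $G$, and then Lemma~\ref{lem:grow} would give a tower of height $d$.

Each graph $G_C$ is clear, so the induction hypothesis applies to it with root $c_C$. Independently sample a host $\Gamma_C$ for it, with map $F_C$ and distinguished vertex $c_C^*$. Form $\Gamma$ from the disjoint union of $M$ and the graphs $\Gamma_C$ as follows. Join each $c_C^*$ to $z(c_C)\in V(M)$ by an edge of length $d_G(c_C,z(c_C))$. Add a vertex $o^*$, and join it to $z(o)$ by an edge of length $d_G(o,z(o))$. For $x\in C$, put $F(x)=F_C(x)$. Let $\pi$ be the identity on $M$, and keep its values on each $\Gamma_C$. Since $d_{G_C}\geq d_G$, this is a host for $G$. Its $2$-connected blocks are blocks of $M$ or of some $\Gamma_C$, so they are as required.

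Condition on $P$, and let $x\in C$. The graph $G_C$ has radius at most $2^{i_C-3}<\rho(x)/4$ around $c_C$. By \eqref{eq:radius} for $G_C$,
\begin{equation}\label{eq:inner}
\E\bigl[d_\Gamma(c_C^*,F(x))\mid P\bigr]\leq 3S\rho(x).
\end{equation}
To reach $F(x)$ from $o^*$, pass through $z(o)$, $z(c_C)$, and $c_C^*$. All distances in $G$ are at most $2R$, so
\[
\E\bigl[d_\Gamma(o^*,F(x))\mid P\bigr]\leq 2R+2SR+2R+6SR\leq 12SR.
\]
This proves \eqref{eq:radius}.

By \eqref{eq:lip}, we have $\rho(c_C)\leq 5\rho(x)/4$, and so $d_G(c_C,z(c_C))\leq 5\rho(x)$. Together with \eqref{eq:inner}, this gives
\begin{equation}\label{eq:anchor}
\E\bigl[d_\Gamma(F(x),z(c_C))\mid P\bigr]\leq 8S\rho(x)
\qquad\text{and}\qquad
d_G(x,z(c_C))\leq 6\rho(x).
\end{equation}

Now fix an edge $uv$. If $P(u)=P(v)=C$, then $uv$ is an edge of $G_C$, and the conditional expectation of $d_\Gamma(F(u),F(v))$ is at most $A_{d-1}\len(uv)$. If $P(u)\neq P(v)$, we go from $F(u)$ to $F(v)$ through $M$. Since $M$ is independent of $P$, the bounds \eqref{eq:anchor} give
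\begin{align*}
\E\bigl[d_\Gamma(F(u),F(v))\mid P\bigr]
&\leq 8S(\rho(u)+\rho(v))+S\bigl(6\rho(u)+\len(uv)+6\rho(v)\bigr)\\
&=14S(\rho(u)+\rho(v))+S\len(uv).
\end{align*}
Averaging over $P$ and using part (iii) of the Partition Lemma, we obtain
\[
\E\, d_\Gamma(F(u),F(v))\leq\bigl(A_{d-1}+14\cdot 36\beta S+S\bigr)\len(uv)\leq A_d\,\len(uv).
\]
This proves \eqref{eq:stretch}, and the theorem follows because $\beta S=O(\log^3 r)$.
\end{proof}

\begin{corollary}\label{cor:blocks}
Let $H$ be $2$-connected and vertex-transitive, and let $X$ be a graph on $m\geq 3$ vertices whose blocks are all minors of $H$. Then every $X$-minor-free metric graph admits a stochastic $O(m\log^3 m)$-embedding into $\Forb(H)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:blocks}, Theorem~\ref{thm:tower} applies with $r=m$ and $d=2m$.
\end{proof}

\begin{corollary}\label{cor:recur}
Let $\mathcal F$ be a proper minor-closed family. If $\mathcal H$ is any set of $2$-connected graphs, none of which recurs in $\mathcal F$, then $\mathcal F\rightsquigarrow\Forb(\mathcal H)$. In particular, $\mathcal F$ embeds with constant distortion into the graphs whose $2$-connected blocks all recur in $\mathcal F$.
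\end{corollary}

\begin{proof}
By the Graph Minor Theorem \cite{RS04}, the set $\mathcal H$ has finitely many minor-minimal members $H_1,\ldots,H_m$ up to isomorphism, and it suffices to exclude these. Apply Theorem~\ref{thm:tower} with $H_1$. The $2$-connected blocks of the host belong to $\mathcal F$, and the construction gives them positive edge lengths. Apply the theorem with $H_2$ to each of these blocks, and glue the new hosts at the images of the cut vertices. Distances add along blocks in both graphs, so no distance shrinks and the two distortions multiply. The new $2$-connected blocks are minors of the old ones, so they exclude both $H_1$ and $H_2$. Continue through $H_m$. For the last assertion, let $\mathcal H$ consist of all the $2$-connected graphs that do not recur in $\mathcal F$.
\end{proof}

\section{Lower bounds}
\label{sec:lower}

\subsection{Subdividing an excluded minor}
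\label{sec:subdivide}

By Lemma~\ref{lem:blocks} and Corollary~\ref{cor:recur}, a family can be randomly planarized if it excludes some graph built from copies of $K_5$ by gluing at vertices, and some graph built in the same way from copies of $K_{3,3}$. It is tempting to allow gluing along edges as well. The following theorem shows that this fails, even if we only subdivide. Let $K_{3,3}^*$ be the graph obtained by subdividing each edge of $K_{3,3}$ once.

\begin{theorem}\label{thm:subdiv}
For infinitely many $n$, there is an $n$-vertex metric graph in $\Forb(K_5,K_{3,3}^*)$ for which every stochastic embedding into planar graphs has distortion $\Omega(\sqrt{\log n})$.
\end{theorem}

The recursive construction and the charging over scales follow \cite{GNRS04,CG04,CJLV08}. The new feature is that one edge of each copy of $K_{3,3}$ takes no part in the recursion, and is made too short to be cut.

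\begin{proof}
Fix an integer $L\geq 1$, and put $\eps=L^{-1/2}$. Take $K_{3,3}$ with sides $\{s,u,p\}$ and $\{t,v,q\}$. Give the vertices $s,q,u,v,p,t$ the heights $0,1,2,2,3,4$, respectively. Color the edge $uv$ blue, and give it length $\eps$. Color the other eight edges red, and subdivide them into edges of length $1$ along which the height changes by $1$. Call the result $Q$, and call the nine paths that represent the edges of $K_{3,3}$ its {\em arcs}. There are $14$ red edges in $Q$. They are covered by four ascending paths of length $4$, which pass through the vertices
\[
(s,t),\qquad (s,v,p,t),\qquad (s,q,u,t),\qquad (s,q,p,t).
\]
Two disjoint arcs are at distance at least $\eps$, and at distance at least $1$ if one of them is blue.

Let $G_0$ be a red edge of length $1$, with terminals $s$ and $t$ at heights $0$ and $1$. To form $G_j$, multiply all lengths and heights in $Q$ by $4^{j-1}$. Then replace each red edge by a copy of $G_{j-1}$, with its terminal $s$ at the lower end and its heights shifted to match. We use $G=G_L$, which has $14^L$ red edges and at most $2\cdot 14^L$ vertices.

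\medskip
\noindent {\em The excluded minors.} The graph $G$ is a subgraph of a graph built from triangles and copies of $K_{3,3}$ by gluing along edges, never along a blue edge. A $3$-connected minor of such a graph is a minor of one of the pieces, so $G$ has no $K_5$ minor.

We claim that in a graph built in this way, every subdivision $K$ of $K_{3,3}$ has a branch path consisting of a single blue edge. This holds for the pieces. Suppose that two graphs with the property are glued along $xy$. Since $K_{3,3}$ is $3$-connected, one side contains no branch vertex of $K$ other than possibly $x$ and $y$. The edges of $K$ on that side, if there are any, form a single path from $x$ to $y$. Replace this path by the edge $xy$, and apply the property on the other side. The edge $xy$ is not blue, so the claim follows. Thus $G$ contains no subdivision of $K_{3,3}^*$. As $K_{3,3}^*$ has maximum degree $3$, it is not a minor of $G$.

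\medskip
\noindent {\em A single copy.} Let $F$ map $V(G)$ into a planar metric graph $\Gamma$ without shrinking any distance. For an edge $e=xy$, put $\len'(e)=d_\Gamma(F(x),F(y))$. Let $\tau_j=\eps 4^{j-1}/2$, and call a red edge {\em $j$-long} if $\len'(e)\geq\tau_j$. A copy of $G_{j-1}$ is {\em blocked} if every ascending red path between its terminals contains a $j$-long edge.

Consider a copy $K$ of $G_j$ in $G$, where $1\leq j\leq L$, and let $f$ be the blue edge of its copy of $Q$. We claim that either $\len'(f)\geq 4^{j-1}/2$, or one of the $14$ copies of $G_{j-1}$ in $K$ is blocked.

Suppose not. In each of the $14$ copies, choose an ascending path with no $j$-long edge. These paths and $f$ form a subdivision of $K_{3,3}$. Map each of its edges to a shortest path in a plane drawing of $\Gamma$. By the van Kampen--Flores theorem (see \cite{Mat03}), every continuous map of $K_{3,3}$ into the plane sends some two disjoint edges to intersecting sets. Hence there are edges $e$ and $e'$ on disjoint arcs whose paths in $\Gamma$ meet. For ends $x\in e$ and $x'\in e'$, this gives
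\begin{equation}\label{eq:meet}
d_G(x,x')\leq d_\Gamma(F(x),F(x'))\leq\len'(e)+\len'(e').
\end{equation}

On the other hand, we can project $G$ onto the copy of $Q$ underlying $K$, viewed as a union of intervals. A vertex in one of the $14$ copies goes to the point of the same height on the corresponding red edge. A vertex outside $K$ goes to the point of nearest height on the arc $st$. This projection lengthens no edge. Therefore $d_G(x,x')\geq\eps 4^{j-1}$, and $d_G(x,x')\geq 4^{j-1}$ if one of $e,e'$ is $f$. If both edges are red, the right side of \eqref{eq:meet} is less than $2\tau_j=\eps 4^{j-1}$. Otherwise it is less than $4^{j-1}/2+\tau_j\leq 4^{j-1}$. Both cases are contradictory, which proves the claim.

\medskip
\noindent {\em Summing over scales.} Now let $F$ be a stochastic $D$-embedding. If $D>1/(4\eps)$, then $D=\Omega(\sqrt L)$ and we are done. Otherwise, since $\len(f)=\eps 4^{j-1}$, Markov's inequality gives
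\[
\Pr\bigl[\len'(f)\geq 4^{j-1}/2\bigr]\leq 2D\eps\leq 1/2.
\]
Thus each copy of $G_j$ contains a blocked copy of $G_{j-1}$ with probability at least $1/2$.

Independently of $F$, choose a random ascending path $W$ between the terminals of $G$: pick one of the four paths of $Q$ uniformly, and continue recursively in each of its four edges. The path $W$ has $4^L$ edges and traverses $4^{L-j}$ copies of $G_j$. Given that it traverses such a copy, it traverses any specified copy of $G_{j-1}$ inside it with probability at least $1/4$. Hence the number $N_j$ of $j$-long edges on $W$ satisfies $\E\, N_j\geq 4^{L-j}/8$.

For each red edge $e$, the values $\tau_j$ for which $e$ is $j$-long sum to at most $\frac43\len'(e)$. Therefore
\[
\frac43\, D\, 4^L\;\geq\;\frac43\,\E\sum_{e\in W}\len'(e)\;\geq\;\sum_{j=1}^L\tau_j\,\E\, N_j\;\geq\;\frac{\eps L\, 4^L}{64}.
\]
So again $D=\Omega(\eps L)=\Omega(\sqrt L)$. Since $L=\Omega(\log n)$, the proof is complete.
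\end{proof}

\subsection{Lower bounds for randomly removing minors}

The dependence on $k$ in Theorem~\ref{thm:packing} is optimal for every target family, by the argument that \cite{BLS10} gives for genus.

\begin{theorem}
Let $\mathcal G$ be an addable family with $K_h\notin\mathcal G$. For every $k\geq 2$, there is a metric graph with at most $k$ pairwise disjoint subgraphs outside $\mathcal G$ for which every stochastic embedding into $\mathcal G$ has distortion $\Omega(\log k/\log h)$.
\end{theorem}

\begin{proof}
Let $G$ be a bounded-degree expander with unit lengths and between $k/2$ and $k$ vertices. It has at most $k$ disjoint non-empty subgraphs. Given a stochastic $D$-embedding into $\mathcal G$, partition the target by Theorem~\ref{thm:cf} and take preimages of the parts. Their diameters do not increase, so $G$ is $O(D\log h)$-decomposable. But an expander on $\Theta(k)$ vertices is $\beta$-decomposable only if $\beta=\Omega(\log k)$.
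\end{proof}

For the remaining bounds we use the following special case of a theorem of Chakrabarti et al. For a $3$-connected graph $H$, let $\mathcal S(H)$ be the family of all minors of graphs built from copies of $H$ by gluing along edges. Every $3$-connected member of $\mathcal S(H)$ is a minor of $H$.

\begin{theorem}[\cite{CJLV08}]\label{thm:cjlv}
For every $3$-connected graph $H$, there are arbitrarily large $n$-vertex metric graphs in $\mathcal S(H)$ for which every stochastic embedding into $\Forb(H)$ has distortion $\Omega(\log n)$. The implied constant depends on $H$.
\end{theorem}

These graphs exclude $K_r$ for $r=|V(H)|+1$. They have too few vertices to contain an $H$-tower of height $\lceil\log_2 n\rceil$ as a minor. Thus the linear dependence on $d$ in Theorem~\ref{thm:tower} is optimal for every $3$-connected $H$.

We can now prove the dichotomy. The planar case is $\mathcal H=\{K_5,K_{3,3}\}$.

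\begin{theorem}\label{thm:dichotomy}
Let $\mathcal H$ be a non-empty set of $3$-connected vertex-transitive graphs. Let $\mathcal X$ be a set of graphs, each block of which is $3$-connected or has at most three vertices. Then $\Forb(\mathcal X)\rightsquigarrow\Forb(\mathcal H)$ if and only if, for every $H\in\mathcal H$, there is some $X\in\mathcal X$ whose blocks are all minors of $H$. If this condition fails, then the worst-case distortion for $n$-vertex graphs is $\Theta(\log n)$.
\end{theorem}

\begin{proof}
Suppose that the condition holds. By Lemma~\ref{lem:blocks}, no member of $\mathcal H$ recurs in $\Forb(\mathcal X)$. Now apply Corollary~\ref{cor:recur}.

Suppose that it fails for some $H\in\mathcal H$. Then every $X\in\mathcal X$ has a block that is not a minor of $H$. This block has more than three vertices, so it is $3$-connected, and hence it is not a minor of any graph in $\mathcal S(H)$. Therefore $\mathcal S(H)\subseteq\Forb(\mathcal X)$, and Theorem~\ref{thm:cjlv} gives the lower bound. Random trees \cite{FRT04} give the matching upper bound.
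\end{proof}

For example, let $X$ be a graph whose blocks are $3$-connected. The least $t$ for which $\Forb(X)\rightsquigarrow\Forb(K_t)$ is exactly the number of vertices in a largest block of $X$. By Theorem~\ref{thm:subdiv}, constant distortion can fail in the planar case when a block is merely a subdivision of a $3$-connected minor of $K_{3,3}$.

\section{Open problems}

The main question that remains is to classify all the minor-closed families that can be randomly planarized. Our results leave open the families with an excluded minor in which some block has a $2$-separation. Theorem~\ref{thm:subdiv} shows that the answer must account for recursions in which only some of the edges take part. We do not know the true distortion for $\Forb(K_5,K_{3,3}^*)$, or even whether it is $o(\log n)$.

On the quantitative side, we do not know whether the term $\log h$ in Theorem~\ref{thm:packing} is necessary, or whether the bound in Theorem~\ref{thm:tower} can be improved to $O(d\log r)$.

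Finally, our hosts may contain several copies of a vertex. It would be interesting to know whether, for every $2$-connected $H$, they can be replaced by $H$-minor-free spanning subgraphs.

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{Bar96}
Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In {\em Proc.\ FOCS}, 1996.

\bibitem{BLS10}
G.~Borradaile, J.~R. Lee, and A.~Sidiropoulos. Randomly removing $g$ handles at once. arXiv:1003.1426, 2010.

\bibitem{CKR05}
G.~Calinescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the $0$-extension problem. {\em SIAM J.\ Comput.}, 34, 2005.

\bibitem{CG04}
D.~E. Carroll and A.~Goel. Lower bounds for embedding into distributions over excluded minor graph families. In {\em Proc.\ ESA}, 2004.

\bibitem{CJLV08}
A.~Chakrabarti, A.~Jaffe, J.~R. Lee, and J.~Vincent. Embeddings of topological graphs: lossy invariants, linearization, and $2$-sums. In {\em Proc.\ FOCS}, 2008.

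\bibitem{CCELV26}
H.-C. Chang, J.~Conroy, W.~Eliot, H.~Le, and Vinayak. Peeling half the onion: embedding $k$-outerplanar graphs into $\ell_1$ and trees with a polynomial distortion (in $k$). arXiv:2610.10888, 2026.

\bibitem{CGNRS06}
C.~Chekuri, A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair. Embedding $k$-outerplanar graphs into $\ell_1$. {\em SIAM J.\ Discrete Math.}, 20, 2006.

\bibitem{CF25}
J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. In {\em Proc.\ STOC}, 2025.

\bibitem{DHH24}
V.~Dujmovi\'c, R.~Hickingbotham, J.~Hodor, G.~Joret, H.~La, P.~Micek, P.~Morin, C.~Rambaud, and D.~R. Wood. The grid-minor theorem revisited. In {\em Proc.\ SODA}, 2024.

\bibitem{EGK14}
M.~Englert, A.~Gupta, R.~Krauthgamer, H.~R\"acke, I.~Talgam-Cohen, and K.~Talwar. Vertex sparsifiers: new results from old techniques. {\em SIAM J.\ Comput.}, 43, 2014.

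\bibitem{FRT04}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. {\em J.\ Comput.\ Syst.\ Sci.}, 69, 2004.

\bibitem{GNRS04}
A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair. Cuts, trees and $\ell_1$-embeddings of graphs. {\em Combinatorica}, 24, 2004.

\bibitem{HLMR25}
J.~Hodor, H.~La, P.~Micek, and C.~Rambaud. Weak coloring numbers of minor-closed graph classes. In {\em Proc.\ SODA}, 2025.

\bibitem{IS07}
P.~Indyk and A.~Sidiropoulos. Probabilistic embeddings of bounded genus graphs into planar graphs. In {\em Proc.\ SoCG}, 2007.

\bibitem{KPR93}
P.~Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In {\em Proc.\ STOC}, 1993.

\bibitem{LN05}
J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. {\em Invent.\ Math.}, 160, 2005.

\bibitem{LS09}
J.~R. Lee and A.~Sidiropoulos. On the geometry of graphs with a forbidden minor. In {\em Proc.\ STOC}, 2009.

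\bibitem{LS13}
J.~R. Lee and A.~Sidiropoulos. Pathwidth, trees, and random embeddings. {\em Combinatorica}, 33, 2013.

\bibitem{MS12}
Y.~Makarychev and A.~Sidiropoulos. Planarizing an unknown surface. arXiv:1206.4898, 2012.

\bibitem{Mat03}
J.~Matou\v{s}ek. {\em Using the Borsuk--Ulam Theorem}. Springer, 2003.

\bibitem{MT01}
B.~Mohar and C.~Thomassen. {\em Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem{OAI26}
OpenAI. Planar graph metrics embed into $L_1$ with constant distortion. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RS86}
N.~Robertson and P.~D. Seymour. Graph minors. V. Excluding a planar graph. {\em J.\ Combin.\ Theory Ser.\ B}, 41, 1986.

\bibitem{RS04}
N.~Robertson and P.~D. Seymour. Graph minors. XX. Wagner's conjecture. {\em J.\ Combin.\ Theory Ser.\ B}, 92, 2004.

\bibitem{Sid10}
A.~Sidiropoulos. Optimal stochastic planarization. In {\em Proc.\ FOCS}, 2010. arXiv:1004.1666.

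\end{thebibliography}

\end{document}
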